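\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\toL}{\stackrel{\mathcal{L}}{\longrightarrow}}

\begin{document}
\title{Chaos Testing and Lyapunov Exponent Estimation of Nonparametric Autoregressive Models: Root-$n$ and Minimax Rates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how fast the top Lyapunov exponent of a nonparametric autoregression can be estimated, and we test for chaos by testing whether it is positive. We show that a truncated product of kernel-estimated Jacobians is root-$n$ consistent and asymptotically normal in every dimension, provided that the map is smooth, invertible and satisfies a rank condition. Chaotic maps of H\'enon type are covered. For one-dimensional maps with critical points, root-$n$ estimation is impossible: the minimax rate under $s$ derivatives is $n^{-(s-1)/(2s+1)}$, and the same estimator attains it. A single $t$-type statistic gives a consistent test with asymptotically correct level in both situations.
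\end{abstract}

\section{Introduction}
Sensitivity to initial conditions is the defining feature of chaos, and it is measured by the top Lyapunov exponent; see \cite{ER}. The standard statistical model for noisy chaos is
\begin{equation}\label{model}
X_t=m(Z_{t-1})+\varepsilon_t,\qquad Z_t=(X_t,\dots,X_{t-d+1})^T,
\end{equation}
where $m:\R^d\to\R$ is unknown and the $\varepsilon_t$ are i.i.d. and independent of the past. Put $g=\nabla m$. For $a\in\R^d$, let $J(a)$ be the companion matrix with first row $a^T$ and ones on the subdiagonal. For a stationary ergodic solution of (\ref{model}), the exponent is the almost sure limit
\[
\lambda=\lim_{t\to\infty}\frac1t\log\big\|J(g(Z_{t-1}))\cdots J(g(Z_0))\big\|;
\]
see \cite{FK}. Testing for chaos means testing
\begin{equation}\label{test}
H_0:\ \lambda\le0\quad\text{versus}\quad H_1:\ \lambda>0.
\end{equation}

The usual approach estimates $m$ nonparametrically and multiplies the estimated Jacobians. It was developed by \cite{MEGN} and \cite{NEGM}; see \cite{ES} for recent implementations. \cite{WL} derived limit distributions for kernel estimates in two scenarios. They obtained the root-$n$ rate in the first, but only a slower rate in the second, which is the one relevant to chaos. \cite{SL} treated neural network estimates, also for $d\ge2$, and constructed a test. Their normal limit uses a block of $M$ Jacobians, with $M$ so much smaller than the sample size that the regression error is negligible, and its rate is $M^{-1/2}$. To our knowledge, it has remained open whether the slower rates are intrinsic. We know of neither a root-$n$ result for chaotic systems nor a lower bound.

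The obstacle is a logarithmic singularity. When $d=1$ we have $\lambda=E\log|m'(X_t)|$, and a Taylor expansion of the logarithm produces $1/m'(X_t)$, which is not integrable at a critical point. \cite{GLL} met the same obstacle in a different problem, that of testing strict stationarity in a parametric double autoregression. They truncated the argument of the logarithm, replaced the sample average by an integral against the true distribution, and differentiated the density instead of the logarithm. We apply their idea to (\ref{test}).

This paper makes two contributions. The first is a root-$n$ central limit theorem for invertible maps in any dimension. It assumes no hyperbolicity and no gap between Lyapunov exponents. For $d\ge2$ the relevant density is that of the direction of a tangent vector. We show that the noise smooths this direction enough to expand the estimator to second order in the error of the estimated gradient.

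The second contribution is the exact minimax rate for one-dimensional maps with nondegenerate critical points, together with the limit distribution. The slower rate found by \cite{WL} thus reflects a real obstruction. However, the optimal rate approaches $n^{-1/2}$ as the smoothness grows.

Several of our tools are classical. Studying matrix products through a Markov chain on projective space, and through its Poisson equation, is standard; see \cite{Bou} and \cite{BQ}. That absolute continuity makes the exponent smooth was shown for independent matrices by \cite{LP}. Noise is used in a similar way in linear response theory; see \cite{GG}. Our treatment of the linear term follows the average derivative method of \cite{HS}.

Section \ref{sec2} defines the estimator and states its asymptotic properties. Section \ref{sec3} constructs the test, Section \ref{sec4} gives examples, and Section \ref{sec5} concludes. Proofs are in the Appendix.

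\section{Estimation of the Lyapunov Exponent}\label{sec2}
\subsection{A Truncated Jacobian Estimator}
Suppose that $Z_0,\dots,Z_{2n}$ are observed. Let $s$ be the smoothness in Assumption \ref{a2} below. Take $K\in C_c^\infty(\R^d)$ with integral one and vanishing moments of orders $1,\dots,s-1$. Put $h=n^{-\kappa}$ and $K_h=h^{-d}K(\cdot/h)$. From the first half of the sample, compute
\[
\hat\mu(z)=\frac1n\sum_{t=1}^nK_h(z-Z_{t-1}),\qquad
\hat m(z)=\frac{1}{n\hat\mu(z)}\sum_{t=1}^nK_h(z-Z_{t-1})X_t .
\]
Let $\hat g=\nabla\hat m$, with $\hat g=0$ where $\hat\mu=0$. Starting from $\hat v_n=e_1$, define for $n\le t<2n$
\[
\hat w_t=J(\hat g(Z_t))\hat v_t,\qquad \hat v_{t+1}=\hat w_t/|\hat w_t|,
\]
with $\hat v_{t+1}=e_1$ if $\hat w_t=0$. The estimator is
\begin{equation}\label{est}
\hat\lambda_n=\frac1n\sum_{t=n}^{2n-1}\hat\varphi_t,\qquad
\hat\varphi_t=\log\big\{(|\hat w_t|\vee n^{-2})\wedge n^2\big\}.
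\end{equation}
The truncation levels are those of \cite{GLL}. Splitting the sample takes the place of their empirical process argument. No block length has to be chosen.

\begin{assumption}\label{a1}
The $\varepsilon_t$ have mean zero, variance $\sigma_\varepsilon^2$ and a Schwartz density $f$. For all $j\ge1$ and $\eta\in(0,1)$, $|f^{(j)}|\le C_{j,\eta}f^{1-\eta}$.
\end{assumption}
\begin{assumption}\label{a2}
For an integer $s\ge3$, $m\in C^s$ has bounded derivatives of orders $1,\dots,s$. For some $\theta\in(0,1)$, $|m(z)|\le\theta^d\max_j|z_j|+C$.
\end{assumption}
\begin{assumption}\label{a3}
There are a closed set $S\subset\R^d$ and a probability measure $\mu$ on $S$ such that, from every $Z_0=z\in S$, the chain $Z_t$ stays in $S$ and its law converges to $\mu$ in total variation. The observations have $Z_0\sim\mu$.
\end{assumption}

Assumption \ref{a1} allows normal and logistic noise, as well as the compactly supported density proportional to $\exp\{-1/(1-x^2)\}$ on $(-1,1)$. If $f>0$, the ergodicity in Assumption \ref{a3} follows from the first two assumptions with $S=\R^d$; see \cite{MT}. We also write $\mu$ for the stationary density.

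\subsection{Asymptotic Properties}
Let $\PP$ be the projective space of $\R^d$, whose points we represent by unit vectors. Write $M\cdot v$ for the direction of $Mv$. Then
\[
Y_t=(Z_t,v_t),\qquad v_{t+1}=J(g(Z_t))\cdot v_t,
\]
is a Markov chain on $S\times\PP$. For $d=1$, $\PP$ is a point and $Y_t$ is just $Z_t$. We consider two situations.

\begin{assumption}[Invertible case]\label{a4}
$s\ge2d+5$ and $\inf_z|\partial_dm(z)|>0$. There is $N\ge d$ such that, for every $Y_0\in S\times\PP$, the map $(X_1,\dots,X_N)\mapsto Y_N$ is almost surely a submersion.
\end{assumption}
\begin{assumption}[Critical case]\label{a5}
$d=1$, $\liminf_{|x|\to\infty}|m'(x)|>0$, and the zero set $\mathcal C$ of $m'$ is finite and nonempty. For $c\in\mathcal C$, $m''(c)\ne0$ and $\mu(c)>0$.
\end{assumption}

The last part of Assumption \ref{a4} is a rank condition of the kind used in Chapter 7 of \cite{MT}. It holds automatically when $d=1$. For analytic $m$, it suffices that for each $Y_0$ the map is a submersion at one point of $\R^N$. Section \ref{sec4} verifies it for maps of H\'enon type.

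To state the first result, define
\begin{gather*}
QF(z,w)=E\{F(Z_1,w)\mid Z_0=z\},\qquad PF(z,v)=QF(z,J(g(z))\cdot v),\\
\varphi(z,v)=\log|J(g(z))v|.
\end{gather*}
Lemma \ref{gap} shows that $P$ has a unique stationary law $\nu$. It also shows that $H=\sum_{j\ge0}\{P^j\varphi-\nu(\varphi)\}$ is twice continuously differentiable in $v$. Put
\[
\Gamma(z,v,a)=\log|J(a)v|+QH(z,J(a)\cdot v),\qquad U(z,v)=\nabla_a\Gamma(z,v,g(z)).
\]
Let $V(z)$ be the Lebesgue density of the vector measure $\int_{\PP}U(z,v)\,\nu(dz,dv)$. Finally, let $\psi=-\operatorname{div}V/\mu$ where $\mu>0$, and $\psi=0$ elsewhere.

\begin{theorem}\label{t1}
Suppose that Assumptions \ref{a1}--\ref{a4} hold and $1/(2s)<\kappa<1/(4d+8)$. Then
\[
\sqrt n(\hat\lambda_n-\lambda)\toL\mathcal N(0,\sigma^2),\qquad
\sigma^2=\nu(H^2)-\nu\{(PH)^2\}+\sigma_\varepsilon^2\mu(\psi^2)<\infty .
\]
If $m$ is additive, that is, $m(z)=\sum_jm_j(z_j)$, then $\sigma^2>0$.
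\end{theorem}

\begin{theorem}\label{t2}
Suppose that Assumptions \ref{a1}--\ref{a3} and \ref{a5} hold and $1/(2s+1)\le\kappa<1/6$. Then there are constants $b_n=O(h^{s-1})$ such that
\[
\sqrt{nh^3}(\hat\lambda_n-\lambda-b_n)\toL
\mathcal N\Big(0,\ \pi^2\sigma_\varepsilon^2\|K'\|_2^2\sum_{c\in\mathcal C}\frac{\mu(c)}{m''(c)^2}\Big).
\]
In particular, $b_n$ can be omitted when $\kappa>1/(2s+1)$.
\end{theorem}

\begin{remark}
In dimension one, chaos requires critical points. Indeed, if $m'$ is bounded away from zero, the differential entropy of $m(X_0)$ is that of $X_0$ plus $\lambda$. Adding $\varepsilon_1$ strictly increases the entropy and restores the law of $X_0$, so $\lambda<0$. For $d\ge2$, invertible maps can have $\lambda$ of either sign; see Section \ref{sec4}.
\end{remark}

The following heuristic, which the proofs do not use, explains the two rates. When $d=1$, differentiating after integration gives the principal value of $\int(\hat m'-m')\mu/m'$. Near $c\in\mathcal C$ this is a Hilbert transform of $\hat m'-m'$ at one point, and it is as variable as $\hat m'(c)$. When $d\ge2$, the derivative of the log-norm of a long product with respect to one factor also has a small denominator. It is the inner product of two directions, one determined by the past and one by the future. Averaging over the future first replaces the singular function by the smooth function $\Gamma$. The error becomes $\int V^T\nabla(\hat m-m)$, and integration by parts turns it into a sample mean.

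\subsection{The Minimax Rate in the Critical Case}
Let the noise be normal, and let $m_0$ satisfy Assumptions \ref{a2} and \ref{a5}. For a small fixed $\epsilon_0>0$, put
\[
\mathcal M=\{m\in C^s(\R):\|m-m_0\|_{C^s}\le\epsilon_0\},\qquad a_n=n^{-(s-1)/(2s+1)}.
\]
Let $\Pr_m$ be the law of the sample under $m$.

\begin{theorem}\label{t3}
$(\mathrm i)$ With $\kappa=1/(2s+1)$,
\[
\lim_{C\to\infty}\limsup_{n\to\infty}\sup_{m\in\mathcal M}{\Pr}_m\{|\hat\lambda_n-\lambda(m)|>Ca_n\}=0.
\]
$(\mathrm{ii})$ For each $\eta>0$ there are $c_0>0$ and $m_n\in\mathcal M$ such that, for large $n$, $\lambda(m_n)\ge\lambda(m_0)+2c_0a_n$ and the total variation distance between $\Pr_{m_n}$ and $\Pr_{m_0}$ is at most $\eta$. Hence every estimator $\tilde\lambda_n$ satisfies
\[
\sup_{m\in\mathcal M}{\Pr}_m\{|\tilde\lambda_n-\lambda(m)|\ge c_0a_n\}\ge(1-\eta)/2.
\]
\end{theorem}

\begin{remark}
If $\lambda(m_0)=0$, part (ii) shows that no test of (\ref{test}) has power exceeding its level by more than $\eta$ against all $m\in\mathcal M$ with $\lambda(m)\ge2c_0a_n$. Taking functions of $z_1$ alone also shows that Assumption \ref{a4} cannot be omitted from Theorem \ref{t1} in any dimension.
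\end{remark}

\section{Testing for Chaos}\label{sec3}
The two limit theorems have different rates, and their variances are awkward to estimate. The device of \cite{IM} avoids both difficulties. Fix $G\ge2$. Take $G$ segments of the series, each with $2n$ transitions, separated by gaps of length $\lceil\sqrt n\rceil$. Compute (\ref{est}) on each segment. Let $\bar\lambda$ and $\hat\sigma^2$ be the sample mean and sample variance of the $G$ estimates, and put
\[
T_n=\sqrt G\,\bar\lambda/\hat\sigma .
\]

\begin{theorem}\label{t4}
Assume either the conditions of Theorem \ref{t1} with $\sigma^2>0$, or those of Theorem \ref{t2} with $\kappa>1/(2s+1)$. Then $\sqrt G(\bar\lambda-\lambda)/\hat\sigma$ converges in law to Student's $t_{G-1}$. If $q_\alpha$ is the upper $\alpha$-quantile of this law, then
\[
\lim_{n\to\infty}\Pr(T_n>q_\alpha)=
\begin{cases}0,&\lambda<0,\\ \alpha,&\lambda=0,\\ 1,&\lambda>0.\end{cases}
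\]
\end{theorem}

The interval $\bar\lambda\pm q_{\alpha/2}\hat\sigma/\sqrt G$ therefore has asymptotic coverage $1-\alpha$. Its length is $O_p(n^{-1/2})$ in the invertible case. When $d=1$ and $s\ge7$, any $\kappa\in(1/(2s),1/12)$ is valid in both cases, so one need not know whether $m$ has critical points.

\section{Examples}\label{sec4}
Consider the maps of H\'enon type
\begin{equation}\label{henon}
m(z)=m_1(z_1)+\beta_2z_2+\dots+\beta_dz_d,\qquad d\ge2,\quad\beta_d\ne0.
\end{equation}

\begin{proposition}\label{p1}
Suppose that Assumptions \ref{a1}--\ref{a3} hold for (\ref{henon}) with $s\ge2d+5$, and that $m_1''\ne0$ almost everywhere. Then Assumption \ref{a4} holds with $N=3d-1$, and $\sigma^2>0$.

In particular this applies when $f>0$, $m_1(x)=L\sin x$ with $L>0$, and $\sum_j|\beta_j|<1$. In that case $\lambda<0$ if $L+\sum_j|\beta_j|<1$, while $\lambda\ge\log L-C_f$ for a constant $C_f$ depending only on $f$.
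\end{proposition}

Thus Theorem \ref{t1} covers systems with arbitrarily large positive exponent. It also covers the quadratic H\'enon map with bounded noise whenever Assumption \ref{a3} holds on a compact set, since $m_1$ can be modified outside that set. In the same way, Theorem \ref{t2} covers the noisy logistic map when Assumption \ref{a3} holds on a compact set and $\mu(1/2)>0$.

\section{Conclusion}\label{sec5}
The top Lyapunov exponent of a smooth invertible autoregression satisfying the rank condition can be estimated at the parametric rate, whether or not the system is chaotic. For one-dimensional maps with nondegenerate critical points, the best rate is $n^{-(s-1)/(2s+1)}$.

Our results do not give the optimal rate for noninvertible maps with $d\ge2$. They also exclude maps that violate the rank condition, such as linear maps with $d\ge2$. We have not optimized the smoothness requirement or the variance in Theorem \ref{t1}, and we have not studied finite-sample performance.

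\appendix
\section*{Appendix}
\section{Proofs of Theorems}
Let $\F_t=\sigma(Z_0,\dots,Z_t)$. The constants $C$ and $\epsilon>0$ may change from line to line. We write $x\lesssim y$ if, for every $\eta>0$, $x\le n^\eta y$ holds with probability tending to one, uniformly in the free variables. Put
\[
\|z\|=\max_j\theta^{j-1}|z_j|,\quad W(z)=(1+\|z\|)^q,\quad
\|F\|_k=\sup_{z\in S}\frac{\|F(z,\cdot)\|_{C^k(\PP)}}{W(z)}.
\]
The exponent $q$ is large and may be increased finitely many times. The functions $F$ need only be measurable in $z$.

Let $r=(nh^{d+2})^{-1/2}$ and $\tau=n^{-\gamma}$. In Theorem \ref{t1} we take $1/2<\gamma<1-2(d+2)\kappa$, and in Theorem \ref{t2} we take $\gamma=1/2$. In both cases $r\tau^{-1/2}\le n^{-\epsilon}$. Define
\[
D=\{\mu\ge\tau\},\quad B=1\{\mu<2\tau\},\quad\chi_n=\chi(\mu/\tau),\quad\delta=\hat g-g,\quad\Delta=\chi_n\delta,
\]
where $\chi:\R\to[0,1]$ is smooth, zero on $(-\infty,1]$ and one on $[2,\infty)$. We have $\hat m-m=R/\hat\mu$, where $R=R_1+R_2$ and
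\begin{align*}
R_1(z)&=\frac1n\sum_{t=1}^nK_h(z-Z_{t-1})\varepsilon_t,\\
R_2(z)&=\frac1n\sum_{t=1}^nK_h(z-Z_{t-1})\{m(Z_{t-1})-m(z)\}.
\end{align*}
Lemmas \ref{dens} and \ref{kern} give
\begin{equation}\label{basic}
\sup|\Delta|\lesssim r\tau^{-1/2},\qquad\mu(W|\Delta|^j)\lesssim r^j\ \ (j=1,2),\qquad\mu(WB)\lesssim\tau .
\end{equation}
With probability tending to one, $\hat\mu\ge\mu/2$ and $|\delta|\le n^{-\epsilon}$ on $D$. Outside this $\F_n$-measurable event we replace $\hat g$ by $g$, which affects no limit. By Lemma \ref{gap}, any $\F_n$-measurable function $F(z)$ satisfies
\begin{equation}\label{mean}
E\Big\{\sum_{t=n}^{2n-1}F(Z_t)\,\Big|\,\F_n\Big\}=n\mu(F)+O\big(\|F\|_0W(Z_n)\big).
\end{equation}

\subsection{Proof of Theorem \ref{t1}}
By Lemma \ref{gap}, $\|H\|_2<\infty$ and $H-PH=\varphi-\nu(\varphi)$. Hence $\sum_{i<t}\{\varphi(Y_i)-\nu(\varphi)\}$ is a martingale with $L^2$-bounded increments, plus an $O_p(1)$ term. Letting $v_0$ run through a basis shows that $\nu(\varphi)=\lambda$. Therefore
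\begin{equation}\label{pois}
\Gamma(z,v,g(z))=\lambda+H(z,v).
\end{equation}

\emph{Step 1: expansion.} Put $\hat Y_t=(Z_t,\hat v_t)$. Since $\hat v_{t+1}$ is $\F_t$-measurable,
\[
\xi_{t+1}=H(\hat Y_{t+1})-QH(Z_t,\hat v_{t+1})
\]
is a martingale difference. The matrices $J(g(z))$ lie in a compact set of invertible matrices. So the second derivatives of $\Gamma$ in $a$ are $O(W(z))$ for $a$ within a fixed distance of $g(z)$.

If $B(Z_t)=0$, the truncation is inactive and
\[
\hat\varphi_t=\Gamma(Z_t,\hat v_t,g(Z_t)+\Delta(Z_t))-QH(Z_t,\hat v_{t+1}).
\]
If $B(Z_t)=1$, we use $|\hat\varphi_t|\le2\log n$. By (\ref{pois}), in both cases
\begin{multline*}
\hat\varphi_t=\lambda+H(\hat Y_t)-QH(Z_t,\hat v_{t+1})+U(\hat Y_t)^T\Delta(Z_t)\\
+O\big(\{W|\Delta|^2+WB\log n\}(Z_t)\big).
\end{multline*}
Both $r^2$ and $\tau$ are at most $n^{-1/2-\epsilon}$. Summing and using (\ref{basic}) and (\ref{mean}), we obtain
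\begin{equation}\label{exp}
\hat\lambda_n-\lambda=\frac1n\sum_{t=n+1}^{2n}\xi_t+\frac1n\sum_{t=n}^{2n-1}U(\hat Y_t)^T\Delta(Z_t)+o_p(n^{-1/2}).
\end{equation}

\emph{Step 2: averages along the estimated directions.} Let $F$ be an $\F_n$-measurable function with $\|F\|_1<\infty$. Put $\tilde F=\sum_{j\ge0}\{P^jF-\nu(F)\}$, so that $\|\tilde F\|_1\le C\|F\|_1$. Then
\begin{multline*}
F(\hat Y_t)-\nu(F)=\big\{\tilde F(\hat Y_t)-Q\tilde F(Z_t,\hat v_{t+1})\big\}\\
+\big\{Q\tilde F(Z_t,\hat v_{t+1})-Q\tilde F(Z_t,J(g(Z_t))\cdot\hat v_t)\big\}.
\end{multline*}
The first terms sum to a martingale plus boundary terms. The second term is at most $C\|F\|_1\{W(|\Delta|+B)\}(Z_t)$ in absolute value, because
\begin{equation}\label{dir}
\operatorname{dist}\big(\hat v_{t+1},J(g(Z_t))\cdot\hat v_t\big)\le C(|\Delta|+B)(Z_t).
\end{equation}
Since $n^{-1/2}$ and $\tau$ are at most $r$, (\ref{basic}) and (\ref{mean}) yield
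\begin{equation}\label{avg}
E\Big\{\Big|\frac1n\sum_{t=n}^{2n-1}F(\hat Y_t)-\nu(F)\Big|\ \Big|\ \F_n\Big\}\lesssim r\|F\|_1 .
\end{equation}
For $F=U^T\Delta$ we have $\|F\|_1\lesssim r\tau^{-1/2}$, and $r^2\tau^{-1/2}\le n^{-1/2-\epsilon}$ by the choice of $\gamma$. Thus the second average in (\ref{exp}) equals $\int V^T\Delta\,dz+o_p(n^{-1/2})$.

\emph{Step 3: smoothness of $V$.} Let $p(z,z')$ be the density of $Z_d$ given $Z_0=z$. The product of the first $d$ Jacobians is a function $M(z,z')$ of $(Z_0,Z_d)$. It has bounded first derivatives and a bounded inverse. We have
\[
H(z,v)=\sum_{j<d}\{P^j\varphi(z,v)-\lambda\}+\int_Sp(z,z')H(z',M(z,z')\cdot v)\,dz'.
\]
The right side extends $H$ to all $z\in\R^d$. By Lemma \ref{dens} and dominated convergence, $\nabla_vH$ is continuously differentiable in $(z,v)$, and it and its derivatives grow at most polynomially. The same is then true of $\nabla_wQH$ and of $U$. Since $\nu=\nu P^d$,
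\[
V(z)=\int p(z_0,z)\,U(z,M(z_0,z)\cdot v_0)\,\nu(dz_0,dv_0).
\]
Hence $V\in C^1$. By Lemma \ref{dens} and Jensen's inequality, $|V|+|\nabla V|\le C_\eta\mu^{1-\eta}$ for each $\eta\in(0,1)$. In particular $|\psi|\le C_\eta\mu^{-\eta}$, so $\psi$ has all moments under $\mu$.

\emph{Step 4: the linear term.} Put $\psi_n=-\operatorname{div}(\chi_nV)/\mu$. It is supported in $D$, equals $\psi$ where $\mu>2\tau$, and satisfies $|\psi_n|\le C_\eta\mu^{-\eta}$. Integration by parts gives
\[
\int V^T\Delta=\int\psi_nR\,\frac{\mu}{\hat\mu}=\int\psi_nR_1+\int\psi_nR_2+o_p(n^{-1/2}).
\]
Here Lemma \ref{kern} bounds the cost of replacing $\mu/\hat\mu$ by one: it is $\lesssim(nh^d)^{-1}\le r^2$.

The term $\int\psi_nR_2$ has mean $\int\psi_nER\lesssim h^s\le n^{-1/2-\epsilon}$. It is the sample mean of a function of $Z_{t-1}$ which, by Lemma \ref{dens}(iii), is bounded by $C_\eta h\mu^{-\eta}$. Geometric mixing and Davydov's covariance inequality (see \citealp{Rio}) bound its variance by $Ch^2/n$. So this term is $o_p(n^{-1/2})$.

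Next, $\int\psi_nR_1=n^{-1}\sum_{t\le n}\bar\psi_n(Z_{t-1})\varepsilon_t$, where $\bar\psi_n(y)=\int\psi_n(z)K_h(z-y)\,dz$. We have $|\bar\psi_n|\le C_\eta\mu^{-\eta}$, and $\bar\psi_n\to\psi$ where $\mu>0$. Hence $\bar\psi_n\to\psi$ in $L^2(\mu)$, and
\[
\sqrt n(\hat\lambda_n-\lambda)=\frac1{\sqrt n}\sum_{t=1}^n\psi(Z_{t-1})\varepsilon_t+\frac1{\sqrt n}\sum_{t=n+1}^{2n}\xi_t+o_p(1).
\]

\emph{Step 5: the limit.} The two sums form one martingale difference array with bounded fourth moments. The conditional variances of the first sum add up to $\sigma_\varepsilon^2\mu(\psi^2)+o_p(1)$. For the second sum, (\ref{dir}) gives
\[
E(\xi_{t+1}^2\mid\F_t)=\{P(H^2)-(PH)^2\}(\hat Y_t)+O\big(\{W(|\Delta|+B)\}(Z_t)\big).
\]
By (\ref{basic}), (\ref{mean}) and (\ref{avg}), the average of these terms converges in probability to $\nu(H^2)-\nu\{(PH)^2\}$. The martingale central limit theorem (\citealp{HH}, Corollary 3.1) gives the stated limit.

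\emph{Step 6: positivity.} For $b>0$, let $D_b=\operatorname{diag}(1,b^{-1},\dots,b^{1-d})$ and $a^{(b)}=(b^ja_j)_{j\le d}$. Then $J(a^{(b)})D_b=bD_bJ(a)$. For $w\ne0$ put $\bar H(z,w)=\log|w|+H(z,w/|w|)$. We obtain
\[
Q\bar H\big(z,J(g^{(b)}(z))D_bv\big)=\log b+Q\bar H\big(z,D_bJ(g(z))v\big).
\]
By (\ref{pois}), $Q\bar H(z,J(g(z))w)=\lambda+\bar H(z,w)$ for all $w\ne0$. Differentiating the display at $b=1$ therefore gives
\[
\sum_jjU_jg_j+F=1+PF,\qquad F(z,v)=\partial_b\bar H(z,D_bv)\big|_{b=1}.
\]
Integration against $\nu$ yields $\int\sum_jjV_jg_j\,dz=1$. If $m$ is additive, $(jg_j)_j$ is the gradient of $m^\circ(z)=\sum_jjm_j(z_j)$. Integration by parts gives $\mu(\psi m^\circ)=1$, so $\sigma^2>0$. \qed

\subsection{Proof of Theorem \ref{t2}}
Here $\hat\varphi_t=\hat\varphi(X_t)$ for an $\F_n$-measurable function $\hat\varphi$ bounded by $2\log n$. Lemma \ref{gap} and the Poisson equation for $\hat\varphi$ give $\hat\lambda_n=\mu(\hat\varphi)+O_p(n^{-1/2}\log n)$. This error is $o_p(r)$.

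Choose disjoint compact intervals $I_c$ centred at the points $c\in\mathcal C$, on which $|m''|$ and $\mu$ are bounded below. Let $\zeta_c$ be a smooth cutoff supported inside $I_c$ and equal to one near $c$. Put $\zeta_*=1-\sum_c\zeta_c$.

\emph{Step 1: away from the critical points.} On the support of $\zeta_*$, $|g|$ is bounded below. Hence
\[
\int\zeta_*(\hat\varphi-\log|g|)\mu=\int\frac{\zeta_*\chi_n\mu}{g}(\hat m-m)'+O\big(\mu(\Delta^2)+\mu(B)\log n\big).
\]
After integration by parts, Lemmas \ref{dens} and \ref{kern} show that the absolute value of the right side is $\lesssim rh+r^2+\tau$. So it is $o_p(r)$.

\emph{Step 2: moving the derivative to the density.} Fix $c$. On $I_c$, Lemma \ref{kern} gives $|\delta^{(j)}|\lesssim rh^{-j}$ for $j\le2$. Note that $r/h\le n^{-\epsilon}$. Put $\rho=(rh)^{1/2}$.

Choose an even function $\ell\in C^2(\R)$ with $\ell(y)=\log|y|$ for $|y|\ge1$ and $\int\{\ell(y)-\log|y|\}\,dy=0$. Let $\ell_\rho(y)=\log\rho+\ell(y/\rho)$. Then
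\[
|\ell_\rho'(y)|\le C(|y|+\rho)^{-1},\qquad|\ell_\rho''(y)|\le C(y^2+\rho^2)^{-1}.
\]
With probability tending to one, each $g_*\in\{g,\hat g\}$ has a derivative bounded away from zero on $I_c$. The image of the measure $\zeta_c\mu\,dx$ under $g_*$ then has the density $(\zeta_c\mu/|g_*'|)\circ g_*^{-1}$. This density is bounded, and its Lipschitz constant is $\lesssim1+rh^{-2}$. Since $\ell_\rho-\log|\cdot|$ has integral zero and is supported in $[-\rho,\rho]$,
\[
\Big|\int\zeta_c\{\ell_\rho(g_*)-\log|g_*|\}\mu\Big|\lesssim\rho^2(1+rh^{-2})=r(h+r/h).
\]
The boundedness of the density also shows that the truncation changes $\int\zeta_c\mu\log|\hat g|$ by $O(n^{-2})$.

Since $|\delta|\le\rho$ with probability tending to one, we may expand $\ell_\rho(g+\delta)$. The integrated remainder is $\lesssim r^2/\rho=r(r/h)^{1/2}$. Therefore
\[
\hat\lambda_n-\lambda=\sum_c\int k_c\delta+o_p(r),\qquad k_c=\zeta_c\mu\,\ell_\rho'(g).
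\]
The bounds on $\ell_\rho$ give $\int|k_c|=O(\log n)$ and, on $I_c$,
\begin{equation}\label{kc}
\begin{gathered}
|k_c(x)|\le\frac C{|x-c|},\qquad|k_c'(x)|\le\frac C{|x-c|^2},\\
k_c(x)=\mu(c)\,\ell_\rho'\{m''(c)(x-c)\}+O(1).
\end{gathered}
\end{equation}
By Lemma \ref{kern}, on $I_c$,
\[
\big|\delta-(R_1/\mu)'-(ER/\mu)'\big|\lesssim rh .
\]
It remains to integrate the two derivatives against $k_c$.

\emph{Step 3: bias.} Put $u=ER/\mu$. On $I_c$, $u^{(j)}=O(h^{s-j})$ for $j\le2$. Since $\ell_\rho'$ is odd, (\ref{kc}) gives $\int_{|x-c|\le h}k_c=O(h)$. Hence
\[
\int_{|x-c|\le h}k_cu'=O\big(h\sup|u'|+h\sup|u''|\big)=O(h^{s-1}).
\]
On $|x-c|>h$, integration by parts and (\ref{kc}) give the bound $O(\sup|u|/h)=O(h^{s-1})$. We set $b_n=\sum_c\int k_cu'$.

\emph{Step 4: the stochastic term.} We have $\int k_c(R_1/\mu)'=n^{-1}\sum_{t\le n}w_c(X_{t-1})\varepsilon_t$, where
\[
w_c(y)=\int k_c(x)\,\partial_x\{K_h(x-y)/\mu(x)\}\,dx .
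\]
For bounded $y$, (\ref{kc}) and a change of variables give
\[
h^2w_c(c+hy)=-\frac1{m''(c)}\int\ell_{\rho/h}\{m''(c)x\}K''(x-y)\,dx+O(h\log n).
\]
Since $\rho/h\to0$, the right side is bounded and converges to
\[
\frac1{m''(c)}\ \mathrm{p.v.}\!\int\frac{K'(x-y)}x\,dx .
\]
For large $|y|$, the first bound in (\ref{kc}) gives $|h^2w_c(c+hy)|\le C/|y|$. Dominated convergence and the $L^2$ isometry of the Hilbert transform yield
\[
h^3\mu(w_c^2)\to\pi^2\|K'\|_2^2\,\mu(c)/m''(c)^2 .
\]
The $w_c$ have disjoint supports for large $n$. As $h^3w_c^2\le C/h$, geometric mixing shows that $n^{-1}\sum_th^3w_c^2(X_{t-1})$ has variance $O\{(nh^2)^{-1}\}=o(1)$. Finally, $\sup|w_c|/(nr)=O\{(nh)^{-1/2}\}$, which gives the Lindeberg condition. The martingale central limit theorem completes the proof. \qed

\subsection{Proof of Theorem \ref{t3}}
(i) For small $\epsilon_0$, Assumptions \ref{a2} and \ref{a5} hold on $\mathcal M$ with common constants. The chains satisfy a common drift condition for $W$, and a common minorization on each compact set. Harris' theorem (see \citealp{HM}) therefore makes the constants in Lemma \ref{gap} uniform over $\mathcal M$. All remainder bounds in the preceding proof, and the bound $\mu(w_c^2)\le Ch^{-3}$, depend only on these constants. Thus $\hat\lambda_n-\lambda=O_p(r+h^{s-1})=O_p(a_n)$ uniformly.

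(ii) Let $h=n^{-1/(2s+1)}$, and let $c$ be a critical point of $m_0$. Take a smooth $\phi\ge0$, not identically zero, supported in $[1,2]$. Put
\[
m_n(x)=m_0(x)+bh^s\phi\{(x-c)/h\},
\]
where $b\ne0$ is small and has the sign of $m_0''(c)$. Then $m_n\in\mathcal M$. Let $P_0,P_n$ be the transition operators and $\mu_0,\mu_n$ the stationary densities.

For $|F|\le1$, put $\tilde F=\sum_j\{P_0^jF-\mu_0(F)\}$, so that $|\tilde F|\le CW$. Then
\[
\mu_n(F)-\mu_0(F)=\mu_n\{(P_n-P_0)\tilde F\}=O(h^s).
\]
So $\mu_n-\mu_0$ is $O(h^s)$ in $L^1$. By the stationarity equation, it is also $O(h^s)$ in the supremum norm.

On the support of the perturbation, $|m_0'|$ is of exact order $h$, while $m_n'-m_0'=O(h^{s-1})$. Hence
\begin{align*}
\lambda(m_n)-\lambda(m_0)&=\int\frac{m_n'-m_0'}{m_0'}\,\mu_0+O(h^{2s-3}+h^s)\\
&=h^{s-1}\Big\{\frac{b\mu_0(c)}{m_0''(c)}\int\frac{\phi(y)}{y^2}\,dy+o(1)\Big\}.
\end{align*}
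Since $h^{s-1}=a_n$, this is the required separation.

If both chains start from $\mu_n$, the Kullback--Leibler divergence of the first from the second is
\[
n\sigma_\varepsilon^{-2}\mu_n\{(m_n-m_0)^2\}\le Cb^2nh^{2s+1}=Cb^2 .
\]
By Pinsker's inequality, the total variation distance between $\Pr_{m_n}$ and $\Pr_{m_0}$ is at most $C|b|+O(h^s)$. This is below $\eta$ for small $b$ and large $n$. The last claim is Le Cam's two-point bound; see Chapter 2 of \cite{Tsy}. \qed

\subsection{Proof of Theorem \ref{t4}}
The $G$ estimates have the same law. By geometric $\beta$-mixing, their joint law is within $o(1)$ of the product law in total variation. After centring at $\lambda$ and scaling, they converge to i.i.d. nondegenerate centred normal variables. This gives the $t_{G-1}$ limit. The limits of $\Pr(T_n>q_\alpha)$ follow because $\hat\sigma\to0$ in probability. \qed

\subsection{Proof of Proposition \ref{p1}}
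Write $w_t=J(g(Z_{t-1}))\cdots J(g(Z_0))v_0=(u_t,\dots,u_{t-d+1})^T$. Then
\[
u_{t+1}=m_1'(X_t)u_t+\sum_{j\ge2}\beta_ju_{t+1-j},
\]
and $u_t$ is $\F_{t-1}$-measurable. Since $w_d\ne0$, one of $u_1,\dots,u_d$ is nonzero. Given $\F_{t-1}$, the variable $m_1'(X_t)$ has no atoms. So $u_t\ne0$ implies $u_{t+1}\ne0$ almost surely, and $u_t\ne0$ for all $t\ge d$.

The map $(X_d,\dots,X_{2d-1})\mapsto(u_{d+1},\dots,u_{2d})$ has a triangular Jacobian with diagonal entries $m_1''(X_t)u_t$, which are almost surely nonzero. For $N=3d-1$, the state $Z_N$ consists of $X_{2d},\dots,X_N$. Moreover, $w_N$ is obtained from $w_{2d}$ by an invertible matrix depending only on these variables. Thus $(X_d,\dots,X_N)\mapsto(Z_N,w_N)$ is almost surely a local diffeomorphism, and Assumption \ref{a4} follows. Since $m$ is additive, $\sigma^2>0$.

Now let $m_1(x)=L\sin x$. If $L+\sum_j|\beta_j|<1$, the recursion for $u_t$ decays geometrically, so $\lambda<0$. In general, start from $v_0=e_1$. Then $u_{t+1}/u_t=L(\cos X_t+c_t)$ with $c_t$ measurable with respect to $\F_{t-1}$. The density of $\varepsilon_1$ modulo $2\pi$ is bounded, so
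\[
-C_f:=\inf_{y,c}E\log|\cos(y+\varepsilon_1)+c|>-\infty .
\]
Hence $E\log|u_t|\ge t(\log L-C_f)$, and $\lambda\ge\log L-C_f$. \qed

\section{Lemmas with proofs}
Assumptions \ref{a1}--\ref{a3} are in force throughout.

\begin{lemma}\label{dens}
For every $q\ge1$, $\eta\in(0,1)$ and $|\alpha|\le s$, the following hold.

$(\mathrm i)$ $P^tW(z)\le(\theta^t\|z\|+C)^q$ for all $t$, and $\mu(W)<\infty$.

$(\mathrm{ii})$ The $d$-step density $p(z_0,z)$ satisfies $|\partial_z^\alpha p|+|\nabla_{z_0}p|\le Cp^{1-\eta}$ and $p\le CW(z_0)/W(z)$. Moreover,
\[
|\partial^\alpha\mu|\le C\mu^{1-\eta},\qquad W\le C\mu^{-\eta},\qquad\int\mu^\eta<\infty .
\]

$(\mathrm{iii})$ $\mu(z')/\mu(z)\to1$ uniformly over $z\in D$ and $|z'-z|\le Ch$.
\end{lemma}

\begin{proof}
Assumption \ref{a2} gives $\|Z_t\|\le\theta\|Z_{t-1}\|+C+|\varepsilon_t|$. Minkowski's inequality and Fatou's lemma give (i).

The density $p$ is the product of the $d$ factors $f(x_i-m(Z_{i-1}))$. The derivative bounds follow from Assumptions \ref{a1} and \ref{a2}. The bound on $p$ follows from the rapid decay of $f$ and
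\[
1+\|Z_d\|\le C(1+\|Z_0\|)\big(1+\max_{i\le d}|\varepsilon_i|\big).
\]
Integrate these bounds against $\mu(dz_0)$ and use Jensen's inequality. As $q$ is arbitrary, this proves (ii).

By (ii), $\mu^\eta$ is Lipschitz. Choosing $\eta$ so that $h/\tau^\eta\to0$ gives (iii).
\end{proof}

\begin{lemma}\label{gap}
Suppose that $d=1$ or that Assumption \ref{a4} holds. Then $P$ has a unique stationary law $\nu$. For every sufficiently large $q$, there are $C$ and $\varrho<1$ such that
\[
\|P^tF-\nu(F)\|_k\le C\varrho^t\|F\|_k,\qquad k=0,1,2 .
\]
In particular, the stationary chain $Z_t$ is geometrically $\beta$-mixing.
\end{lemma}

\begin{proof}
For $d=1$, take $N=1$; then all three norms coincide.

\emph{Step 1: smoothing.} Composition with the projective action of $N$ Jacobians has norm at most some $C_N\ge1$ on $C^k(\PP)$, for $k\le2$. This constant does not depend on $q$. Take $q$ so large that $C_N\theta^{qN}<1/2$. By Lemma \ref{dens}(i), $C_NP^NW\le W/2$ outside a compact set $S_0\subset S$.

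Fix $y_0\in S\times\PP$ and $\epsilon>0$. Let $X=(X_1,\dots,X_N)$. Choose a smooth $\zeta:\R^N\to[0,1]$, compactly supported in the open set where $X\mapsto Y_N$ is a submersion for $Y_0=y_0$, such that
\[
E_{y_0}\{(1-\zeta(X))W(Z_N)\}<\epsilon .
\]
Both properties persist for $y=(z,v)$ in a neighbourhood of $y_0$. Write
\[
P^NF(y)=E_y\{\zeta(X)F(Y_N)\}+E_y\{(1-\zeta(X))F(Y_N)\}.
\]
The law of $X$ does not depend on $v$. So the second term and its $v$-derivatives up to order $k$ are at most $C_N\epsilon\|F\|_k$.

For the first term, use a partition of unity on the support of $\zeta$. On each piece, complete $Y_N$ to a coordinate system with some of the $X_i$, change variables, and integrate out those $X_i$. The result is $\int F(y')\,k(y,y')\,dy'$, where $F$ is extended by zero and the kernel is $C^2$ and compactly supported in $y'$. Derivatives in $y$ now fall on the kernel. So the first term has $C^2$ norm at most $C_\epsilon\|F\|_0$ near $y_0$.

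Covering $S_0\times\PP$ by finitely many neighbourhoods gives the Doeblin--Fortet inequality
\begin{equation}\label{DF}
\|P^NF\|_k\le\tfrac12\|F\|_k+C\|F\|_0 .
\end{equation}
Since $\epsilon$ was arbitrary, the functions $P^NF$ with $\|F\|_0\le1$ are also equicontinuous at each point. By the Arzel\`a--Ascoli theorem, $1_{S_0}P^N$ is compact for the norm $\|\cdot\|_0$. The remaining part of $P^N$ has norm at most $1/2$, and $P$ is power bounded by Lemma \ref{dens}(i).

The uniform ergodic theorem of \cite{YK} now applies. It says that $P$ has finitely many eigenvalues of modulus one, that they are semisimple and of finite multiplicity, and that the rest of the spectrum lies in a smaller disc.

\emph{Step 2: the corresponding eigenfunctions are constant.} Let $PF=\omega F$ with $|\omega|=1$. By Step 1, $F$ is continuous. It is bounded because $|F|\le\|F\|_0\limsup_tP^tW\le C$. So the martingale $\omega^{-t}F(Y_t)$ converges almost surely to a limit $\Xi$, and $F(y)=E_y\Xi$.

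We first show that $\Xi$ takes finitely many values. The functions $F_j(y)=E_y\Xi^j$ satisfy $PF_j=\omega^jF_j$ and $\omega^{-jt}F_j(Y_t)\to\Xi^j$ almost surely. They lie in a finite-dimensional space, so there is a nontrivial relation $\sum_jc_jF_j=0$. Eigenfunctions with distinct eigenvalues are independent, so we may assume that $\omega^j$ is the same for all $j$ with $c_j\ne0$. Then $\sum_jc_j\Xi^j=0$ almost surely from every starting point. Thus $\Xi$ lies in a fixed finite set.

Suppose that $d\ge2$. Fix $z\in S$ and a plane in $\R^d$, with projective line $\mathcal L$. Run the chains from $(z,v)$, $v\in\mathcal L$, with the same noise. By Fubini's theorem, almost surely $\Xi(v)$ exists and lies in the finite set for almost every $v\in\mathcal L$.

By Fatou's lemma, $\liminf_tW(Z_t)<\infty$ almost surely. So there is a subsequence along which $Z_t\to z_\infty$, $\omega^{-t}\to\omega_\infty$, and the Jacobian products, restricted to the plane and normalized, converge to a nonzero linear map $\Lambda$. Therefore
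\[
\Xi(v)=\omega_\infty F(z_\infty,\Lambda\cdot v)\quad\text{for almost every }v\in\mathcal L .
\]
The right side is continuous on $\mathcal L\setminus\ker\Lambda$. This set is a circle with at most one point removed, so it is connected. A continuous function on it that lies almost everywhere in a finite set is constant. Hence $\Xi(v)=\Xi(v')$ almost surely for almost all pairs $(v,v')$. Taking expectations and using continuity, $F(z,\cdot)$ is constant on $\mathcal L$.

Any two directions lie on a projective line, so $F$ depends only on $z$. For $d=1$ this is trivial. Assumption \ref{a3} now gives $\omega^tF(z)\to\mu(F)$. So either $F=0$, or $\omega=1$ and $F$ is constant.

\emph{Step 3: conclusion.} By Steps 1 and 2, $P^t$ converges geometrically in operator norm to a projection onto the constants. This defines $\nu$ and proves the case $k=0$. If $\nu(F)=0$, (\ref{DF}) then gives
\[
\|P^{(j+1)N}F\|_k\le\tfrac12\|P^{jN}F\|_k+C\varrho^{jN}\|F\|_0 .
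\]
Iterating, and using that $P$ is bounded for $\|\cdot\|_k$, proves the cases $k=1,2$ with a possibly larger $\varrho<1$. The mixing statement follows by taking $F=F(z)$ and using $\mu(W)<\infty$.
\end{proof}

\begin{lemma}\label{kern}
Under the conditions of Theorem \ref{t1} or \ref{t2}, put $e(z)=\{nh^d\mu(z)\}^{-1/2}$. Uniformly on $D$, for $|\alpha|\le3$,
\begin{gather*}
|\partial^\alpha(\hat\mu-\mu)|+|\partial^\alpha R|\lesssim h^{-|\alpha|}\mu e,\qquad
|\partial^\alpha(R_2-ER)|\lesssim h^{1-|\alpha|}\mu e,\\
|\partial^\alpha ER|\lesssim h^{s-|\alpha|}\mu,\qquad
|\partial^\alpha(\hat m-m)|\lesssim h^{-|\alpha|}e .
\end{gather*}
On compact sets, $\partial^\alpha ER=O(h^{s-|\alpha|})$. Also, $D$ has volume $\lesssim1$.
\end{lemma}

\begin{proof}
By Lemma \ref{dens}, $|z|\lesssim1$ on $D$, which gives the volume bound. The same lemma shows that the derivatives of $\mu$ and $m\mu$ up to order $s$ are $\lesssim\mu(z)$ within distance $Ch$ of $z\in D$. We have $E\hat\mu=K_h*\mu$ and
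\[
ER=ER_2=\{K_h*(m\mu)-m\mu\}-m(K_h*\mu-\mu).
\]
Taylor's formula and the vanishing moments of $K$ give the bias bounds. They are dominated by $h^{-|\alpha|}\mu e$, because $h^s\le(nh^d)^{-1/2}$ and $\mu$ is bounded.

For the centred sums, truncate $\varepsilon_t$ at $n^\eta$. Since all its moments are finite, the effect is negligible. The summands of $\partial^\alpha\hat\mu$ and $\partial^\alpha R_1$ are then $\lesssim h^{-d-|\alpha|}$. By Lemma \ref{dens}(iii), their second moments are $\lesssim\mu(z)h^{-d-2|\alpha|}$. The summands of $\partial^\alpha R_2$ carry an extra factor $h$.

Form blocks of length $\lceil\log^2n\rceil$. By Lemma \ref{gap} and Berbee's coupling (see \citealp{Rio}), the odd blocks can be replaced by independent copies outside an event of probability $o(1)$, and so can the even blocks. Bernstein's inequality then bounds the deviations of $\partial^\alpha\hat\mu$ and $\partial^\alpha R_1$ by
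\[
n^{C\eta}h^{-|\alpha|}\big[\{\mu/(nh^d)\}^{1/2}+(nh^d)^{-1}\big],
\]
and those of $\partial^\alpha R_2$ by $h$ times this. The failure probability is smaller than any power of $n$. The first term in brackets equals $\mu e$, and it dominates the second on $D$.

After the deterministic derivatives of $m(z)$ are factored out, all the sums have Lipschitz constants polynomial in $n$. A union bound over a grid of polynomial size makes the estimates uniform on $D$.

Finally, $\sup_De\le n^{-\epsilon}$. So with probability tending to one $\hat\mu\ge\mu/2$ on $D$, and $|\partial^\alpha\hat\mu|\lesssim h^{-|\alpha|}\mu$. The quotient rule for $R/\hat\mu$ gives the bound on $\hat m-m$.
\end{proof}

\end{document}
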